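\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notations}{Notations}

\newcommand{\bo}{\bar{\omega}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\allowdisplaybreaks[4]

\begin{document}

\title{Asymptotic Behavior of the Steady Prandtl System\\ with Adverse Pressure Gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the downstream behavior of steady boundary layers that stay attached when the pressure gradient is not favorable. For an arbitrary outer flow, we prove that any two monotone attached solutions of finite displacement thickness merge as $x\to\infty$. For the decelerating wedge flows $U=(x+1)^m$, $m_*<m<0$, where $m_*\approx-0.0904$, we extend Serrin's convergence theorem with no smallness assumption. The similarity solution is not unique in this range, and we give a necessary and sufficient condition on monotone initial data for an attached solution to converge to a given one. In particular, localized monotone data either separate at a finite distance or converge to the Falkner--Skan profile chosen by Hartree, and we find the optimal rate. The comparison functions are built from translations of the stream function and from the first eigenfunction of the linearized operator.
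\end{abstract}

\section{Introduction}

We study the steady Prandtl system
\begin{equation}\label{prandtl}
\begin{gathered}
uu_x+vu_y-u_{yy}+p'(x)=0,\\
u_x+v_y=0,
\end{gathered}
\end{equation}
for $x>0$, $y>0$, subject to
\begin{equation}\label{boundary}
u(x,0)=v(x,0)=0,\quad u(0,y)=u_0(y),\quad \lim_{y\to\infty}u(x,y)=U(x).
\end{equation}
The outer flow $U$ is smooth and positive on $[0,\infty)$, and $UU'+p'=0$. The pressure gradient is called favorable if $p'\le0$ and adverse if $p'>0$. In the von Mises variables
\begin{equation}\label{vM}
Y=\int_0^y u(x,y')\,dy',\qquad W(x,Y)=u^2(x,y),
\end{equation}
the system becomes
\begin{equation}\label{W}
W_x-\sqrt W\,W_{YY}=(U^2)',\qquad W(x,0)=0,\qquad W(x,\infty)=U^2(x).
\end{equation}
The basic existence result is due to Oleinik \cite[Theorem 2.1.1]{OS}.

\begin{theorem}[Oleinik]\label{Oleinik}
Let $u_0\in C_b^{2,\nu}([0,\infty))$ for some $\nu\in(0,1)$. Suppose that $u_0>0$ for $y>0$, and that
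\[
u_0(0)=0,\quad u_0'(0)>0,\quad u_0(\infty)=U(0),\quad u_0''(y)-p'(0)=O(y^2)\ \text{ as } y\to0 .
\]
Then \eqref{prandtl}--\eqref{boundary} has a classical solution on an interval $[0,X)$ such that, on $[0,X_0]\times[0,\infty)$ for every $X_0<X$:
\begin{enumerate}
\item $u,u_y,u_{yy}$ are bounded and continuous, and $u_x,v,v_y$ are locally bounded and continuous;
\item $u>0$ for $y>0$, and $u_y$ has a positive lower bound near $y=0$;
\item $u\to U$ uniformly as $y\to\infty$.
\end{enumerate}
\end{theorem}

All initial data below satisfy these hypotheses. We call a solution with properties 1--3 \emph{attached} on $[0,X)$, and \emph{globally attached} if $X=\infty$.

For the wedge flows $U=(x+1)^m$, $m>-1$, there are the Falkner--Skan solutions
\begin{equation}\label{FSflow}
\bar u=U(x)f'(z),\qquad z=\sqrt{\tfrac{m+1}{2}}\,(x+1)^{\frac{m-1}{2}}y,
\end{equation}
where
\begin{equation}\label{FS}
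\begin{gathered}
f'''+ff''+\beta(1-f'^2)=0,\qquad \beta=\tfrac{2m}{m+1},\\
f(0)=f'(0)=0,\qquad f'(\infty)=1,\qquad 0<f'<1\ \text{ for } z>0.
\end{gathered}
\end{equation}
If $m\ge0$, then $f$ is unique. For $m<0$, solutions with $f''(0)>0$ exist when $m>m_*$, where $m_*\approx-0.0904$ (that is, $\beta>\beta_*\approx-0.1988$), and they form a continuum \cite{IK,Hartman,Hartman72}. Exactly one of them tends to $1$ at a Gaussian rate. Hartree \cite{Hartree} proposed it as the physical one, and we call it the \emph{Hartree profile}. For the others, $1-f'$ decays like $z^{-b}$, where
\begin{equation}\label{b}
b=-2\beta=-\frac{4m}{m+1}\in(0,1).
\end{equation}

Our subject is the behavior of attached solutions as $x\to\infty$. The classical result is the following \cite{Serrin}.

\begin{theorem}[Serrin]
If $U=(x+1)^m$ with $m\ge0$, then the solutions of \eqref{prandtl}--\eqref{boundary} satisfy $\|u-\bar u\|_{L^\infty_y}/U\to0$ as $x\to\infty$.
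\end{theorem}

Serrin also showed, for a wider class of favorable gradients, that the downstream profile is asymptotically independent of $u_0$; see also Peletier \cite{Peletier}. For the Blasius flow $m=0$, rates were obtained by Iyer \cite{Iyer20} and by Wang and Zhang \cite{WZ}, and the optimal rate $(x+1)^{-1}$ by Jia, Lei and Yuan \cite{JLY}. Gao and Zhao \cite{GZ} derived this rate, with optimal bounds on derivatives, from the principal eigenfunction of the linearized operator, and they indicated how their method would apply to $m>0$. Iyer \cite{IyerFS} proved decay estimates for small perturbations of the profiles with $m\ge 0$. Li and Wang \cite{LW} treated wall suction at constant pressure.

For adverse gradients, the rigorous theory has concentrated on separation. We refer to Matsui and Shirota \cite{MS}, Dalibard and Masmoudi \cite{DM}, Shen, Wang and Zhang \cite{SWZ}, and Duong, Ghoul, Iyer and Maekawa \cite{DGIM}. The layers that do not separate have been studied formally and numerically. Chen and Libby \cite{CL} computed the eigenvalues governing small departures from the Falkner--Skan profiles, and the role of the algebraically decaying solutions was discussed by Goldstein \cite{Goldstein} and by Brown and Stewartson \cite{BS}. To our knowledge, no nonlinear convergence theorem was available for any $m<0$, even for small perturbations.

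We answer three questions: whether an attached layer forgets its initial profile when $p'$ is arbitrary, which solution of \eqref{FS} is selected when $m<0$, and how fast it is reached.

\paragraph{Arbitrary Outer Flow Case:}
Let
\[
E(x)=\int_0^\infty u\,(U^2-u^2)\,dy=\int_0^\infty (U^2-W)\,dY ,
\]
which is $U^3$ times the energy thickness of the layer.

\begin{theorem}\label{main1}
Let $u_1,u_2$ be globally attached solutions with the same outer flow $U$. Assume that $u_i(0,\cdot)$ is nondecreasing and $U(0)-u_i(0,\cdot)\in L^1(0,\infty)$ for $i=1,2$. Then $\int_0^\infty U^5dx=\infty$, and for all $x\geq 0$
\begin{equation}\label{L1main}
\int_0^\infty|W_1-W_2|(x,Y)\,dY\le E_1(0)+E_2(0),\qquad E_i(x)\ge c\Big(\int_0^xU^5\Big)^{\frac12},
\end{equation}
with an absolute constant $c>0$. In particular, $\|W_1-W_2\|_{L^1_Y}/\|U^2-W_i\|_{L^1_Y}\to0$. If moreover
\begin{equation}\label{Gortler}
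U'(x)\int_0^xU\le B\,U^2(x)\qquad\text{for all }x\ge0
\end{equation}
with some $B\ge0$, then for $x\ge1$
\begin{equation}\label{Linfmain}
\frac{\|W_1-W_2\|_{L^\infty_Y}}{U^2(x)}\lesssim\Big(\int_0^xU^5\Big)^{-\frac14}.
\end{equation}
\end{theorem}

No hypothesis on the pressure is made in \eqref{L1main}. Condition \eqref{Gortler} restricts acceleration only. It holds for every nonincreasing $U$, every log-concave $U$ and every power $(x+1)^m$.

\paragraph{Decelerating Wedge Flow Case:}
Let $U=(x+1)^m$ with $m_*<m<0$. Given a flow $\bar u$ of the form \eqref{FSflow} with $f''(0)>0$, we measure the error in both the velocity and the wall shear:
\[
d(x)=\frac{\|u-\bar u\|_{L^\infty_y}}{U(x)}+\Big|\frac{u_y(x,0)}{\bar u_y(x,0)}-1\Big| .
\]

\begin{theorem}\label{main2}
Let $f$ be any solution of \eqref{FS} with $f''(0)>0$, and let $u$ be globally attached. If
\begin{equation}\label{tail}
\lim_{y\to\infty}y^b\big(u_0(y)-\bar u(0,y)\big)=0,
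\end{equation}
then $d(x)\to0$ as $x\to\infty$. Conversely, if $u_0$ is nondecreasing and $\|u-\bar u\|_{L^\infty_y}/U\to0$, then \eqref{tail} holds.
\end{theorem}

Thus the Hartree profile attracts every globally attached solution with $u_0-1=o(y^{-b})$. The data may be large and non-monotone, and they may exceed the outer flow. This justifies Hartree's choice, and it shows that the other profiles are selected by the tail of the data.

\begin{theorem}\label{main3}
Let $f$ be the Hartree profile, and let $\lambda=\lambda(m)$ be the principal eigenvalue of the operator $\cL$ in \eqref{L}. Then $1<\lambda<2$. If $u$ is globally attached and $|u_0(y)-1|\lesssim(1+y)^{-k}$ with $k>b$, $k\ne b+\lambda$, then
\begin{equation}
d(x)\lesssim(x+1)^{-\frac{m+1}{2}\min\{\lambda,\,k-b\}} .
\end{equation}
In particular, $d(x)\lesssim(x+1)^{-\frac{m+1}{2}\lambda}$ if $k\ge3$.
\end{theorem}

\begin{theorem}\label{main4}
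Let $f$ be the Hartree profile. Let $u_0\in C_b^{3,\nu}$ be nondecreasing with $1-u_0=o(y^{-b})$. Then either $u_y(x,0)\to0$ as $x$ tends to a finite point $X^*$, or $u$ is globally attached and $d(x)\to0$. There is $\delta=\delta(m)>0$ such that the second alternative holds whenever
\begin{equation}\label{basin}
W(0,Y)\ge\big(1-\delta(1+Y)^{-b}\big)\bar W(0,Y)\qquad\text{for all }Y\ge0,
\end{equation}
where $\bar W$ is the von Mises transform of $\bar u$.
\end{theorem}

\paragraph{Optimality of the Rate:}
\begin{example}\label{example}
Let $f$ be the Hartree profile, and let $\chi$ be a smooth cutoff equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $\varepsilon>0$, the solution with
\[
u_0(y)=\bar u(0,2y)-\tfrac32p'(0)\,y^2\chi(y/\varepsilon)
\]
is globally attached. For large $x$, each of the two terms in $d(x)$ is bounded above and below by positive multiples of $(x+1)^{-\frac{m+1}{2}\lambda}$. This is verified at the end of Section 5.
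\end{example}

We now explain the proofs. For wedge flows we use the similarity form of the von Mises variables,
\begin{equation}\label{nvM}
\xi=\tfrac{m+1}{2}\ln(x+1),\qquad \psi=\frac{Y}{\ell},\qquad \ell=\sqrt{\tfrac{2}{m+1}}\,e^{\xi},\qquad \omega=\frac{W}{U^2}.
\end{equation}
Then $U^2=e^{-b\xi}$, $d\psi=\sqrt\omega\,dz$ at fixed $x$, and \eqref{W} reads
\begin{equation}\label{omega}
\cP[\omega]:=\omega_\xi-\sqrt\omega\,\omega_{\psi\psi}-\psi\omega_\psi+b(1-\omega)=0 .
\end{equation}
A solution of \eqref{FS} gives a steady state $\bo$ through $\bo(f(z))=f'(z)^2$. The linearized operator at $\bo$ is
\begin{equation}\label{L}
\cL g=-\sqrt{\bo}\,g''-\psi g'-\Big(b+\frac{\bo''}{2\sqrt{\bo}}\Big)g .
\end{equation}

The strategy comes from Gao and Zhao \cite{GZ}, who treat $b=0$. They work in variables of the type \eqref{nvM} and observe that a symmetry, translation in $x$, yields the positive eigenfunction $\psi\bo'$. They first prove a rough convergence result, and then sharpen it with a barrier built on this eigenfunction. When $b>0$, translation in $x$ is no longer a symmetry and $\bo$ is not concave. The zeroth order coefficient of $\cL$ has the wrong sign, and it blows up like $-1/\psi$ at the wall.

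The symmetry that survives for every $U$ is translation in $Y$. It gives
\begin{equation}\label{key}
\cL\bo'=\bo',\qquad \bo'>0\ \text{ on }[0,\infty).
\end{equation}
This function violates the boundary condition, but with the favorable sign, which forces $\lambda>1$. At the nonlinear level, we compare $\omega$ with large translates of $\bo$, corrected in the manner of Fife and McLeod \cite{FM}. The translations shrink as $\xi$ grows, and a second barrier removes them in finite $\xi$. The first eigenfunction then gives the sharp rate. Since $\sqrt{\bo}\,\bo''=b\neq0$ at the wall, the nonlinear error does not vanish there, and we absorb it with a corrector that also carries the algebraic tail.

For general $U$, the same symmetry means that $Y$, regarded as a function of $U^2-W$, solves an equation that contains only its derivatives. This leads to a weighted $L^1$ contraction in Crocco-type variables. Estimates of this kind were used for the unsteady system by Xin and Zhang \cite{XZ} and by Jia, Lei and Yuan \cite{JLY26}. With the weight used here, the pressure drops out entirely. The lower bound for $E$ in \eqref{L1main} is a rigorous relative of Thwaites' quadrature formula \cite{Thwaites}.

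\begin{remark}
Theorem \ref{main1} compares solutions at equal values of the stream function, and we do not claim that the exponent in \eqref{Linfmain} is optimal. Theorems \ref{main2}--\ref{main4} are in the physical variables. They do not cover profiles with $f''(0)=0$, and so they exclude the endpoint $m=m_*$.
\end{remark}

Section 2 collects the auxiliary lemmas. Theorem \ref{main1} is proved in Section 3 and Theorem \ref{main2} in Section 4. Section 5 contains the proofs of Theorems \ref{main3} and \ref{main4}. The principal eigenvalue of $\cL$ is studied in Appendix \ref{app}.

\begin{notations}
We write $F\lesssim G$ for $F\le CG$, and $F\sim G$ if also $G\lesssim F$. Constants may depend on $U$, $f$, $k$ and the solutions under consideration. They do not depend on the independent variables or on the small parameters, unless this is indicated. We set $h=U^2-W$, $H=1-\omega$ and $\bar H=1-\bo$. A subscript $0$ on these functions, or on $\omega$, denotes the value at $x=0$.
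\end{notations}

\section{Preliminary}

We begin with the properties of $W$ for a general outer flow.

\begin{lemma}\label{basic}
Let $u$ be attached on $[0,X)$, and let $X_0<X$. On $[0,X_0]\times[0,\infty)$, the functions $W$, $W_Y$, $\sqrt WW_{YY}$ are bounded and continuous, and $W\ge c(X_0)\min\{Y,1\}$. Uniformly for $x\in[0,X_0]$,
\[
W_x\to0\ \text{ as }Y\to0,\qquad W\to U^2,\ \ W_Y\to0\ \text{ as }Y\to\infty .
\]
Moreover, $W$ is smooth for $x,Y>0$. If $u_0$ is nondecreasing, then $W_Y>0$ for $x>0$, $Y\ge0$.
\end{lemma}

\begin{proof}
We have $W_Y=2u_y$ and $\sqrt WW_{YY}=2u_{yy}$. At the wall, \eqref{prandtl} gives $u_{yy}=p'$, so $W_x=2(u_{yy}-p')$ vanishes there. The decay of $W_Y$ follows by interpolation between $W\to U^2$ and the bound on $W_{YY}$. Smoothness is interior parabolic regularity. Finally, $q=W_Y$ solves $q_x=(\sqrt Wq_Y)_Y$, is positive near the wall and tends to $0$ at infinity. The strong maximum principle gives the last claim.
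\end{proof}

In terms of $t=\int_0^xU$, equation \eqref{W} takes the form
\begin{equation}\label{h}
h_t=\frac uU\,h_{YY}.
\end{equation}
The following continuation criterion is used only for Theorem \ref{main4} and Example \ref{example}; see \cite{MS} and \cite[Sections 3 and 6]{SWZ}.

\begin{lemma}\label{continuation}
Let $p'>0$, and let $u_0\in C_b^{3,\nu}$ be nondecreasing. If the maximal interval $[0,X^*)$ on which the solution is attached is bounded, then $u_y(x,0)\to0$ as $x\to X^*$.
\end{lemma}

In the rest of this section, $U=(x+1)^m$ with $m_*<m<0$. We quote the following facts from \cite[Chapter XIV, Sections 7 and 9]{Hartman}; for the threshold $m_*$ see \cite{IK,Hartman72}.

\begin{lemma}\label{f}
There is $\tau_m>0$ such that the solutions of \eqref{FS} are parametrized by $f''(0)\in[0,\tau_m]$. They satisfy $f''>0$ for $z>0$. If $f''(0)=\tau_m$ (the Hartree profile), then $1-f'$ and $f''$ are $O(e^{-z^2/2+Cz})$. If $f''(0)<\tau_m$, then $z^b(1-f')\to c$ and $z^{b+1}f''\to bc$ for some $c>0$.
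\end{lemma}

\begin{lemma}\label{barw}
Let $f''(0)>0$. Then $\bo\in C^1([0,\infty))$, $\bo'>0$ on $[0,\infty)$, $\bo\sim\min\{\psi,1\}$, and
\[
\sqrt{\bo}\,|\bo''|\lesssim(1+\psi)^{-2},\qquad \lim_{\psi\to0}\sqrt{\bo}\,\bo''=b,\qquad A:=\lim_{\psi\to\infty}\psi^b\bar H\in[0,\infty).
\]
We have $A=0$ exactly for the Hartree profile, and then $\bar H,\bo',\bo''$ are $O(e^{-\psi^2/3})$ at infinity. Moreover, $b<1$.
\end{lemma}

\begin{proof}
We have $\bo'=2f''$, $\sqrt{\bo}\,\bo''=2f'''$ and $f(z)/z\to1$. Differentiating \eqref{FS} gives $f''''+ff'''=(2\beta-1)f'f''=O(z^{-b-1})$, and the integrating factor $\exp\int f$ yields $f'''=O(z^{-b-2})$. The remaining properties of $\bo$ follow from Lemma \ref{f} and \eqref{FS}. For the Hartree profile, integrating $\cP[\bo]=0$ gives
\[
(1-b)\int_0^\infty\bar H\,d\psi=\int_0^\infty\frac{\bo'^2}{2\sqrt{\bo}}\,d\psi>0 .\qedhere
\]
\end{proof}

The next comparison principle allows for the singular coefficient at the wall and for a moving boundary.

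\begin{lemma}\label{comparison}
Let $\omega$ come from a solution that is attached beyond $\xi_2$. Let
\[
G=\{\xi_1<\xi\le\xi_2,\ s(\xi)<\psi<L\},
\]
where $s\ge0$ is continuous and $L\le\infty$. Let $V\ge0$ be continuous on $\overline G$ and smooth in $G$, with $\sqrt V\,V_{\psi\psi}$ bounded. If $L=\infty$, assume that $V\to1$ uniformly as $\psi\to\infty$.
\begin{enumerate}[(i)]
\item If $\cP[V]\le0$ in $G$ and $V\le\omega$ on the parabolic boundary, then $V\le\omega$ in $G$.
\item If $\cP[V]\ge0$ and $V\ge c\min\{\psi,1\}$ in $G$ for some $c>0$, and $V\ge\omega$ on the parabolic boundary, then $V\ge\omega$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=V-\omega$ in case (i) and $g=\omega-V$ in case (ii). In both cases
\[
g_\xi\le\sqrt\omega\,g_{\psi\psi}+\psi g_\psi+\Big(b+\frac{V_{\psi\psi}}{\sqrt\omega+\sqrt V}\Big)g .
\]
Where $g>0$, both $\omega$ and $V$ are at least $c\min\{\psi,1\}$, so the bracket is at most $C/\min\{\psi,1\}$. Take a smooth positive function $\zeta$ on $(0,\infty)$ that equals $1+\psi^{1/4}$ near $0$ and is constant for large $\psi$. Near $0$ we have $\sqrt\omega\,\zeta''\le-c\psi^{-5/4}$. Hence, for some $\Lambda$,
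\[
\sqrt\omega\,\zeta''+\psi\zeta'+\frac{C\zeta}{\min\{\psi,1\}}<\Lambda\zeta\qquad\text{in }G.
\]
Therefore $e^{-\Lambda\xi}g/\zeta$ has no positive maximum in $G$.
\end{proof}

Finally, we construct the corrector.

\begin{lemma}\label{corrector}
Let $f''(0)>0$ and $k\ge b$. Set $\mu=k-b$ and $\Theta=(1+\psi)^{-k-1}$. There are a smooth positive function $\Phi=\Phi_k$ on $(0,\infty)$ and constants $0<r<R$, $K>0$ such that
\begin{gather}
\Phi\sim\bo\,(1+\psi)^{-k},\qquad \lim_{\psi\to\infty}\psi^k\Phi=1,\qquad|\Phi'|+\sqrt{\bo}\,|\Phi''|\lesssim\Theta,\label{Phi1}\\
(\cL-\mu)\Phi\ge\tfrac12\Theta-K\mathbf 1_{[r,R]}.\label{Phi2}
\end{gather}
Moreover, if $|g|\le\varepsilon\Phi$ and $\sqrt{\bo}\,|g_{\psi\psi}|\le\varepsilon\Theta$ with $\varepsilon$ small, then $|g|\le\bo/2$ and
\begin{equation}\label{expansion}
\big|\cP[\bo+g]-g_\xi-\cL g\big|\lesssim\varepsilon^2\Theta .
\end{equation}
\end{lemma}

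\begin{proof}
Let $\Phi=\psi-K_0\psi^{3/2}$ near $0$ and $\Phi=\psi^{-k}+\psi^{-k-1}$ for large $\psi$, and join the two pieces by a smooth positive function. Then \eqref{Phi1} holds. By Lemma \ref{barw},
\[
\lim_{\psi\to0}(\cL-\mu)\Phi=\tfrac34K_0\sqrt{\bo'(0)}-\frac{b}{2\bo'(0)},
\]
and we fix $K_0$ so that this limit is $1$. At infinity, $(\cL-\mu)\Phi=\psi^{-k-1}+O(\psi^{-k-2})$. This proves \eqref{Phi2}. The left side of \eqref{expansion} equals
\[
\Big|\big(\sqrt{\bo+g}-\sqrt{\bo}\big)g_{\psi\psi}+\Big(\sqrt{\bo+g}-\sqrt{\bo}-\frac{g}{2\sqrt{\bo}}\Big)\bo''\Big|
\lesssim\frac{|g|}{\bo}\sqrt{\bo}\,|g_{\psi\psi}|+\frac{g^2}{\bo^2}\sqrt{\bo}\,|\bo''|,
\]
which is at most $C\varepsilon^2\big(\Theta+(1+\psi)^{-2k-2}\big)\lesssim\varepsilon^2\Theta$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

In this section $U$ is arbitrary, and all solutions satisfy the hypotheses of Theorem \ref{main1}. In particular $0<E(0)<\infty$. Put $q=W_Y$. By Lemma \ref{basic}, for $x>0$ the map $Y\mapsto h(x,Y)$ decreases strictly from $U^2$ to $0$. We denote its inverse by $Y=P(x,\eta)$, $0<\eta\le U^2(x)$. Any function of $Y$ can then be regarded as a function of $\eta$, or of $u=\sqrt{U^2-\eta}$. For each $x>0$ we have $q\to0$ as $\eta\to0$.

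\subsection{Growth of the Energy Thickness}

\begin{lemma}\label{Elower}
The function $E$ is finite, continuous and increasing, and $\frac{d}{dx}E^2\ge cU^5$ with an absolute constant $c>0$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the equation $h_x=\sqrt Wh_{YY}$ and an integration by parts give
\[
\frac{d}{dx}\int_0^\infty(h-\varepsilon)_+\,dY=\int_0^{P(x,\varepsilon)}\frac{q^2}{2u}\,dY-(uq)\big|_{\eta=\varepsilon}.
\]
Note that $du=\frac{q}{2u}\,dY$ and that $q$ is bounded on bounded intervals of $x$. Integrating in $x$ and letting $\varepsilon\to0$, we find that $E$ is finite and locally Lipschitz, with $E'=\int_0^Uq\,du$. Since $E=\int_0^U2u(U^2-u^2)q^{-1}du$, the Cauchy--Schwarz inequality gives
\[
EE'\ge\Big(\int_0^U\sqrt{2u(U^2-u^2)}\,du\Big)^2=cU^5 .\qedhere
\]
\end{proof}

\begin{lemma}\label{Eupper}
There is $L_0>0$ such that $E\le8U^2\max\{L_0,\sqrt t\}$ for all $x$, where $t=\int_0^xU$. Consequently, $\int_0^\infty U=\int_0^\infty U^5=\infty$.
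\end{lemma}

\begin{proof}
We use $t$ as the evolution variable. Let $q_0=q(0,\cdot)\ge0$, so that $\int_0^\infty sq_0(s)\,ds=E(0)$. Choose $L_0$ with $e^2\int_{L_0}^\infty sq_0\,ds\le E(0)/4$. Fix $t$ and put $L=\max\{L_0,\sqrt t\}$. For $0\le t'\le t$ and $Y\ge L$, define
\[
\hat h(t',Y)=\frac{E(t)}{L}\,e^{1+t'/L^2-Y/L}+\int_L^\infty e^{1+t'/s^2-Y/s}q_0(s)\,ds .
\]
Since $\hat h_{t'}=\hat h_{YY}\ge0$ and $u\le U$, this is a supersolution of \eqref{h}. At $t'=0$ we have $\hat h\ge\int_Y^\infty q_0=h_0$. At $Y=L$, the monotonicity of $h$ and of $E$ gives $h\le E(t')/L\le\hat h$. Hence $h\le\hat h$, and
\[
E(t)\le4LU^2+\int_{4L}^\infty\hat h(t,Y)\,dY\le4LU^2+e^{-2}E(t)+\tfrac14E(0)\le 4LU^2+\tfrac12E(t).
\]
This is the first claim. It implies $U^2\ge E(0)/(8\max\{L_0,\sqrt t\})$. If $t$ stayed bounded as $x\to\infty$, then $U$ would have a positive lower bound, which is absurd. So $t\to\infty$, and $\int U^5dx=\int U^4dt=\infty$.
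\end{proof}

\subsection{The $L^1$ Estimate}

\begin{proposition}\label{contraction}
For all $x\ge0$, we have $\|W_1-W_2\|_{L^1_Y}\le E_1(0)+E_2(0)$.
\end{proposition}

\begin{proof}
We work in the variables $(x,\eta)$, in which $u=\sqrt{U^2-\eta}$ is the same function for both solutions. Let $N_i=-\partial_\eta P_i=1/q_i$. Differentiating $h_i(x,P_i)=\eta$ in $x$, and using $\partial_Y=-q_i\partial_\eta$, we get
\begin{equation}\label{Peq}
\partial_xP_i=\big((U^2)'-W_{i,x}\big)N_i=u\,\partial_\eta q_i ,
\end{equation}
where $W_{i,x}$ is the derivative at fixed $Y$. Set $D=N_1-N_2$ and $Q=q_2-q_1$. These two functions have the same sign, and by \eqref{Peq}
\begin{equation}\label{Deq}
D_x=(uQ_\eta)_\eta,\qquad uQ_\eta+(U^2)'D=W_{1,x}N_1-W_{2,x}N_2=:J .
\end{equation}
By Lemma \ref{basic} and the lower bound on $u_y$ near the wall, $J\to0$ as $\eta\to U^2$, locally uniformly in $x$.

For small $\varepsilon,\delta>0$, put $\eta_\delta=U^2(x)-\delta$ and $I(x)=\int_\varepsilon^{\eta_\delta}(\eta-\varepsilon)|D|\,d\eta$. This function is locally Lipschitz for $x>0$, and almost everywhere
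\[
I'=\int_\varepsilon^{\eta_\delta}(\eta-\varepsilon)\operatorname{sgn}(Q)\,(uQ_\eta)_\eta\,d\eta+(U^2)'(\eta_\delta-\varepsilon)|D|\big|_{\eta=\eta_\delta}.
\]
Replace $\operatorname{sgn}$ by a smooth odd increasing approximation $S$. Integrate by parts, drop the nonpositive term containing $S'(Q)Q_\eta^2$, and let $S\to\operatorname{sgn}$. By \eqref{Deq}, the two terms at $\eta_\delta$ combine, and we obtain
\[
I'\le(\eta_\delta-\varepsilon)|J|\big|_{\eta=\eta_\delta}-\int_\varepsilon^{\eta_\delta}u\,\partial_\eta|Q|\,d\eta
\le U^2|J|\big|_{\eta=\eta_\delta}+(u|Q|)\big|_{\eta=\varepsilon}.
\]
The last step is another integration by parts, using $u_\eta<0$. Integrate over $[x_0,x]$ with $x_0>0$, and let first $\delta\to0$ and then $\varepsilon\to0$. The right side tends to zero by dominated convergence, so
\[
\int_0^{U^2}\eta|D|\,d\eta\,\Big|_{x}\le\int_0^{U^2}\eta|D|\,d\eta\,\Big|_{x_0}\le\int_0^{U^2}\eta(N_1+N_2)\,d\eta\,\Big|_{x_0}=E_1(x_0)+E_2(x_0).
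\]
Since $P_i=\int_\eta^{U^2}N_i$, computing the area between the two graphs in two ways gives
\[
\int_0^\infty|W_1-W_2|\,dY=\int_0^{U^2}|P_1-P_2|\,d\eta\le\int_0^{U^2}\eta|D|\,d\eta .
\]
It remains to let $x_0\to0$. The case $x=0$ is trivial.
\end{proof}

\subsection{The $L^\infty$ Estimate}

\begin{lemma}\label{gradient}
Let $0<x_1<x_2$, $M=\max_{[x_1,x_2]}U$ and $\kappa=\max_{[x_1,x_2]}(UU')_+$. Then
\[
u_y^2(x_2,y)\le27\Big(\kappa M+\frac{M^3}{x_2-x_1}\Big)\qquad\text{for all }y\ge0.
\]
\end{lemma}

\begin{proof}
As a function of $(x,u)$, the shear $\tau=u_y$ satisfies Crocco's equation
\[
u\tau_x+UU'\tau_u=\tau^2\tau_{uu}\quad(0<u<U),\qquad \tau\tau_u=-UU'\quad(u=0),
\]
and $\tau\to0$ as $u\to U$. Define
\[
\hat\tau=a(x)\Big(3-\frac uM-\frac{u^2}{M^2}\Big),\qquad a^2=3\kappa M+\frac{3M^3}{x-x_1}.
\]
Then $a\le\hat\tau\le3a$, $-3a/M\le\hat\tau_u<0$ and $|a'|\le a^3/(6M^3)$. We have $\tau<\hat\tau$ for $x$ near $x_1$. Suppose there is a first point of contact in $(x_1,x_2]$. If it lies on $u=0$, then
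\[
-\kappa\le-UU'=\tau\tau_u\le\hat\tau\hat\tau_u=-3a^2/M<-\kappa,
\]
which is impossible. If it is interior, then $\tau_x\ge\hat\tau_x$, $\tau_u=\hat\tau_u$ and $\tau_{uu}\le-2a/M^2$. This gives
\[
-\frac{2a^3}{M^2}\ge\tau^2\tau_{uu}\ge-3M|a'|-\frac{3\kappa a}{M}\ge-\frac{3a^3}{2M^2},
\]
which is also impossible. Hence $\tau\le3a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Lemmas \ref{Elower}, \ref{Eupper} and Proposition \ref{contraction} give $\int_0^\infty U^5=\infty$ and \eqref{L1main}. Now assume \eqref{Gortler}, which says that $t^{-B}U$ is a nonincreasing function of $t$. It suffices to prove \eqref{Linfmain} for large $t$.

Let $M=\max_{[t/2,t]}U=U(t_1)$. Then $U\ge2^{-B}M$ on $[t_1/2,t_1]$, so $E_i(t)^2\gtrsim M^4t$ by Lemma \ref{Elower}. Lemma \ref{Eupper} then gives $M\lesssim U(t)$. The interval of $x$ corresponding to $[t/2,t]$ has length at least $t/(2M)$, and on it $UU'\le2BM^3/t$. By Lemmas \ref{gradient} and \ref{Eupper},
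\[
0\le\partial_YW_i\lesssim\frac{U^2}{\sqrt t}\lesssim\frac{U^4}{E_i}.
\]
For $\phi=W_1-W_2$ we have $\|\phi\|_{L^\infty_Y}^2\le2\|\phi_Y\|_{L^\infty_Y}\|\phi\|_{L^1_Y}$. Together with \eqref{L1main}, this proves \eqref{Linfmain}.
\end{proof}

\section{Proof of Theorem \ref{main2}}

From now on $U=(x+1)^m$ with $m_*<m<0$. In this section $u$ is globally attached. At $x=0$ we have $\psi/z\to1$ and $H_0=(1+u_0)(1-u_0)$. Hence \eqref{tail} is equivalent to
\begin{equation}\label{tail2}
\lim_{\psi\to\infty}\psi^bH_0(\psi)=A,
\end{equation}
where $A\ge0$ is the constant of Lemma \ref{barw}. Note also that $2t\le\ell^2$, and that $t\sim e^{2\xi}$ for $\xi\ge1$.

\subsection{Estimates of the Overshoot and the Tail}

\begin{lemma}\label{overshoot}
If \eqref{tail2} holds, then $\sup_\psi(\omega-1)_+\to0$ as $\xi\to\infty$. In particular, $\omega$ is bounded.
\end{lemma}

\begin{proof}
We use Nash's argument \cite{Nash}. For $\kappa>0$, let $g=W-U^2-\kappa$. The support of $g_+$ is compact in $Y\in(0,\infty)$, locally uniformly in $t$. On it, \eqref{h} reads $g_t=ag_{YY}$, where $a=\sqrt{1+(g+\kappa)/U^2}\ge1$ is increasing in $g$. For a smooth convex function $F$ vanishing on $(-\infty,0]$, it follows that
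\[
\frac{d}{dt}\int F(g)\,dY=-\int\big(aF''+a_gF'\big)g_Y^2\,dY\le-\int F''(g)\,g_Y^2\,dY .
\]
Hence $\|g_+\|_{L^1}$ and $\|g_+\|_{L^\infty}$ are nonincreasing, and $\frac{d}{dt}\|g_+\|_{L^2}^2\le-2\|\partial_Yg_+\|_{L^2}^2$.

Let $I=\|g_+(0)\|_{L^1}$. The inequality $\|g_+\|_{L^2}^6\lesssim\|g_+\|_{L^1}^4\|\partial_Yg_+\|_{L^2}^2$ gives $\|g_+\|_{L^2}^2\lesssim I^2t^{-1/2}$. So $\|\partial_Yg_+\|_{L^2}^2\lesssim I^2t^{-3/2}$ at some point of $[t/2,t]$. By the inequality $\|g_+\|_{L^\infty}^2\le2\|g_+\|_{L^2}\|\partial_Yg_+\|_{L^2}$ at that point and the monotonicity of $\|g_+\|_{L^\infty}$,
\[
\|g_+(t)\|_{L^\infty}\lesssim It^{-1/2}.
\]

For any $\delta>0$ we have $W(0,Y)-1\le\delta Y^{-b}$ for large $Y$. Since $b<1$, this gives $I\le C_\delta+C\delta^{1/b}\kappa^{1-1/b}$. Given $\xi\ge1$ and $\varepsilon>0$, take $\kappa=\varepsilon e^{-b\xi}$. Then
\[
\sup_\psi\,(\omega(\xi,\psi)-1)\le\varepsilon+C_\delta e^{-(1-b)\xi}+C\delta^{1/b}\varepsilon^{1-1/b}.
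\]
Let $\xi\to\infty$, then $\delta\to0$, then $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{taillemma}
Suppose that $\omega$ is bounded, $k\ge b$, and $A_1\le\psi^kH_0\le A_2$ for large $\psi$. Then there is $C$, depending also on $A_1,A_2$, such that
\[
A_1e^{-(k-b)\xi}-\frac C\psi\le\psi^kH(\xi,\psi)\le A_2e^{-(k-b)\xi}+\frac C\psi\qquad\text{for }\xi\ge0,\ \psi\ge1 .
\]
\end{lemma}

\begin{proof}
The function $H$ solves $\mathcal MH:=H_\xi-\sqrt\omega H_{\psi\psi}-\psi H_\psi-bH=0$. For $\psi\ge R_0$ with $R_0$ large,
\[
\big|\mathcal M(e^{-(k-b)\xi}\psi^{-k})\big|\lesssim\psi^{-k-2},\qquad \mathcal M(\psi^{-k-1})\ge\tfrac12\psi^{-k-1}.
\]
So for large $C$, the function $A_2e^{-(k-b)\xi}\psi^{-k}+C\psi^{-k-1}$ is a supersolution in $\psi>R_0$. It dominates $H$ for $1\le\psi\le R_0$ and at $\xi=0$. The maximum principle gives the upper bound, and the lower bound follows in the same way.
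\end{proof}

\subsection{Convergence of $\omega$}

Let $\Phi=\Phi_b$. For a small constant $\gamma>0$ and a function $s(\xi)\ge0$, define
\begin{equation}\label{Vpm}
V^\pm(\xi,\psi)=(\bo\pm\gamma\Phi)\big(\psi\pm s(\xi)\big),
\end{equation}
where $V^-$ is considered only for $\psi\ge s(\xi)$. By \eqref{expansion} and \eqref{Phi2},
\begin{equation}\label{shift}
\pm\cP[V^\pm]\ge\gamma\big(\tfrac12\Theta-K\mathbf 1_{[r,R]}\big)+(s'+s)(\bo'\pm\gamma\Phi')-C\gamma^2\Theta ,
\end{equation}
with the right side evaluated at $\psi\pm s$. The term $(s'+s)\bo'$ is the nonlinear counterpart of \eqref{key}. On the lateral boundaries the required inequalities are automatic: $V^+\ge0=\omega$ at $\psi=0$, and $V^-=0\le\omega$ at $\psi=s(\xi)$.

\begin{proposition}\label{uniform}
If \eqref{tail2} holds, then $\|\omega-\bo\|_{L^\infty_\psi}\to0$ as $\xi\to\infty$.
\end{proposition}

\begin{proof}
Let $K_1=K/\min_{[r,R]}\bo'$. For $a>0$ and $\xi_1\ge0$, take
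\[
s(\xi)=K_1\gamma+(a-K_1\gamma)e^{-(\xi-\xi_1)},\qquad \xi\ge\xi_1 .
\]
Then $s>0$ and $s'+s=K_1\gamma$. By \eqref{shift} and \eqref{Phi1}, $\pm\cP[V^\pm]\ge(\frac\gamma2-C\gamma^2)\Theta\ge0$ for small $\gamma$, \emph{whatever the size of $a$}. If $\omega\le V^+$ at $\xi=\xi_1$, then Lemma \ref{comparison} propagates this inequality. Since $\bo$ is Lipschitz, we then get
\[
\limsup_{\xi\to\infty}\,\sup_\psi\,(\omega-\bo)\le C\gamma .
\]
Likewise, $\omega\ge V^-$ at $\xi=\xi_1$ gives the same bound for $\bo-\omega$; for $\psi\le s$ we use $\bo\le Cs$. It therefore suffices to find, for each small $\gamma$ and each sign, suitable $a$ and $\xi_1$.

\smallskip
\noindent\textbf{Step 1: The lower bound.} Take $\xi_1=0$. We need
\[
H_0(\psi+a)\le\bar H(\psi)+\gamma\Phi(\psi)\qquad\text{for }\psi\ge0 .
\]
Choose $R_1$ such that $H_0\le(A+\frac\gamma2)\psi^{-b}\le\bar H+\gamma\Phi$ for $\psi\ge R_1$. The inequality then holds on $[R_1,\infty)$ for every $a$. On $[0,R_1]$ the right side has a positive lower bound, so the inequality holds for large $a$.

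\smallskip
\noindent\textbf{Step 2: The upper bound by the Hartree profile.} By Lemmas \ref{overshoot} and \ref{taillemma}, there is $R_2=R_2(\gamma)$ such that
\begin{equation}\label{R2}
H(\xi,\psi)\ge\big(A-\tfrac\gamma4\big)\psi^{-b}\qquad\text{for }\xi\ge0,\ \psi\ge R_2 .
\end{equation}
In this step we build $V^+$ from the Hartree profile $\bo_*$, whatever the value of $A$. Fix $a\ge R_2$ so large that $1-V^+(\xi_1,\psi)\le-\frac\gamma2(\psi+a)^{-b}$ for all $\psi\ge0$. We need
\[
H(\xi_1,\psi)\ge-\tfrac\gamma2(\psi+a)^{-b}.
\]
For $\psi\ge a$ this follows from \eqref{R2}, because $2^b<2$. For $\psi\le a$ it holds when $\xi_1$ is large, by Lemma \ref{overshoot}. Hence $\limsup_{\xi\to\infty}\sup_\psi(\omega-\bo_*)\le0$. This completes the proof if $A=0$.

\smallskip
\noindent\textbf{Step 3: The upper bound for $A>0$.} Let $\gamma<A$, and build $V^+$ from $\bo$. For large $a$ we have $1-V^+(\xi_1,\psi)\le(A-\frac\gamma2)(\psi+a)^{-b}$. By \eqref{R2}, this is at most $H(\xi_1,\psi)$ for $\psi\ge R_2$. By Step 2, we can fix $\xi_1$ so that $H(\xi_1,\cdot)$ has a positive lower bound on $[0,R_2]$. Increasing $a$ then gives $\omega\le V^+$ at $\xi=\xi_1$.
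\end{proof}

Uniform convergence gives no information on the wall shear. To control it, we let the shift vanish at a finite $\xi$.

\begin{lemma}\label{wall}
If $\varepsilon$ is small and $|\omega-\bo|\le\varepsilon$ on $[\xi_1,\xi_1+1]\times[0,\infty)$, then $|\omega-\bo|\lesssim\varepsilon\,\bo$ at $\xi=\xi_1+1$.
\end{lemma}

\begin{proof}
We use \eqref{Vpm} in the region $\psi<r/2$, with $s=\theta\gamma(\xi_1+1-\xi)$. Then $|s'+s|\le\theta\gamma$, and $\psi\pm s<r$ for small $\gamma$. By \eqref{shift}, we can fix $\theta\in(0,1)$ so that $\pm\cP[V^\pm]\ge0$ in this region for all small $\gamma$.

At $\xi=\xi_1$ we have $\pm(V^\pm-\bo)\ge c\,\theta\gamma$, because $\bo'$ has a positive lower bound on $[0,r]$. At $\psi=r/2$ we have $\pm(V^\pm-\bo)\ge\gamma\Phi(r/2\pm s)\ge c\gamma$. With $\gamma=C\varepsilon$, Lemma \ref{comparison} therefore gives $V^-\le\omega\le V^+$. At $\xi=\xi_1+1$ the shift is zero, so $|\omega-\bo|\le\gamma\Phi\lesssim\varepsilon\bo$ for $\psi\le r/2$. For $\psi\ge r/2$ the claim is immediate.
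\end{proof}

\subsection{Convergence of $u$}

\begin{lemma}\label{physical}
If $\varepsilon\le1/2$ and $|\omega-\bo|\le\varepsilon\bo$ at some $\xi$, then $d(x)\lesssim\varepsilon$ at the corresponding $x$.
\end{lemma}

\begin{proof}
The ratio of the wall shears is $\omega_\psi(\xi,0)/\bo'(0)=1+O(\varepsilon)$. Given $\psi$, let
\[
z=\int_0^\psi\omega^{-1/2}d\psi',\qquad\bar z=\int_0^\psi\bo^{-1/2}d\psi' .
\]
Then $z\sim\bar z$ and $|z-\bar z|\lesssim\varepsilon\bar z$. At the point with similarity coordinate $z$,
\[
\Big|\frac uU-f'(z)\Big|\le\big|\sqrt\omega-\sqrt{\bo}\big|+|f'(\bar z)-f'(z)|\lesssim\varepsilon\Big(1+\sup_{z'>0}z'f''(z')\Big).
\]
The supremum is finite by Lemma \ref{f}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion follows from Proposition \ref{uniform} and Lemmas \ref{wall} and \ref{physical}.

For the converse, let $u_0$ be nondecreasing and $\|u-\bar u\|_{L^\infty_y}/U\to0$. Then $\psi=\int_0^z(u/U)\,dz'\to f(z)$ locally uniformly. Hence $H(\xi,Z)\to\bar H(Z)$ for each fixed $Z>0$. Fix $\theta\in(0,\frac12)$ and $Z>1/\theta$. Given $\xi$, put $Y_0=Z\ell$ and
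\[
\Gamma(t',Y)=\frac{(Y-Y_0)^2+2t'}{(\theta Y_0)^2}\qquad\text{for }0\le t'\le t,\ |Y-Y_0|\le\theta Y_0 .
\]
Since $u\le U$, this is a supersolution of \eqref{h}. It satisfies $\Gamma\ge1$ on the lateral sides, and $\Gamma(t,Y_0)\le(\theta Z)^{-2}$. Let $S$ be the supremum of $h$ on this rectangle. As $h\ge0$ and $h_0$ is nonincreasing, the maximum principle gives
\[
h_0\big((1+\theta)Y_0\big)(1-\Gamma)\le h\le h_0\big((1-\theta)Y_0\big)+S\,\Gamma .
\]
In particular,
\begin{equation}\label{sandwich}
\big(1-(\theta Z)^{-2}\big)\,h_0\big((1+\theta)Y_0\big)\le h(t,Y_0)\le h_0\big((1-\theta)Y_0\big)+(\theta Z)^{-2}S .
\end{equation}
We have $Y^bh=c_m\psi^bH$ with $c_m=(\frac{2}{m+1})^{b/2}$. Multiply the first inequality in \eqref{sandwich} by $Y_0^b$, and let $\xi\to\infty$, then $Z\to\infty$, then $\theta\to0$. This gives $\limsup_{\psi\to\infty}\psi^bH_0\le A$. Lemma \ref{taillemma} now shows that $h\lesssim Y^{-b}$ wherever $\psi\ge1$, so $S\lesssim Y_0^{-b}$. The same limits in the second inequality give $\liminf_{\psi\to\infty}\psi^bH_0\ge A$. This proves \eqref{tail2}.
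\end{proof}

\section{Proof of Theorems \ref{main3} and \ref{main4}}

In this section $\bo$ is the Hartree profile. Let $\lambda\in(1,2)$ and $\varphi>0$ be the principal eigenvalue and eigenfunction of Proposition \ref{eigenvalue}. Let $b\le k\le b+2$, and let $\mu=k-b$, $\Phi=\Phi_k$ and $\Theta$ be as in Lemma \ref{corrector}. By Proposition \ref{eigenvalue},
\begin{equation}\label{phibound}
\varphi\lesssim\Phi,\qquad\sqrt{\bo}\,|\varphi''|\lesssim\Theta,\qquad\varphi/\Phi\to0\ \text{ as }\psi\to\infty .
\end{equation}
Set $K_2=K/\min_{[r,R]}\varphi$.

\subsection{Sharp Comparison Functions}

\begin{lemma}\label{barrier}
Let $C_0>0$, and let $\gamma_0>0$ be small depending on $C_0$. Let $\gamma=\gamma_0e^{-\mu(\xi-\xi_1)}$. Suppose that, for one choice of sign, $\alpha(\xi)$ satisfies
\[
\alpha'+\lambda\alpha=\pm K_2\gamma,\qquad\alpha^2\le C_0\gamma_0\gamma\qquad\text{for }\xi\ge\xi_1 .
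\]
Then $V=\bo+\alpha\varphi\pm\gamma\Phi$ satisfies $|V-\bo|\le\bo/2$ and $\pm\cP[V]\ge0$.
\end{lemma}

\begin{proof}
For $g=\alpha\varphi\pm\gamma\Phi$, inequality \eqref{Phi2} gives
\[
\pm(g_\xi+\cL g)=K_2\gamma\varphi+\gamma(\cL-\mu)\Phi\ge\tfrac12\gamma\Theta .
\]
By \eqref{phibound} and \eqref{expansion}, the nonlinear error is at most $C(\alpha^2+\gamma^2)\Theta\le C(C_0+1)\gamma_0\gamma\Theta$.
\end{proof}

We apply the lemma with $\alpha=\pm\alpha_*$, where
\[
\alpha_*(\xi)=K_2\gamma_0\int_0^{\xi-\xi_1}e^{-\lambda(\xi-\xi_1-s)-\mu s}\,ds .
\]
Since $\mu/2\le1<\lambda$, we have $\alpha_*\le\frac{K_2\gamma_0}{\lambda-1}e^{-\mu(\xi-\xi_1)/2}$, so the hypothesis on $\alpha^2$ holds. Thus, for small $\gamma_0$, the functions
\begin{equation}\label{sharp}
\bo+(\alpha_*\varphi+\gamma\Phi)\quad\text{and}\quad\bo-(\alpha_*\varphi+\gamma\Phi)
\end{equation}
are a supersolution and a subsolution. They equal $\bo\pm\gamma_0\Phi$ at $\xi=\xi_1$, and they satisfy the hypotheses of Lemma \ref{comparison} with $s=0$, $L=\infty$.

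\subsection{Sharp Decay Estimates of $u$}

\begin{proof}[Proof of Theorem \ref{main3}]
Since $\lambda<2$, we may assume $k\le b+2$. We have $|H_0|\lesssim(1+\psi)^{-k}$, so \eqref{tail2} holds with $A=0$. By Proposition \ref{uniform} and Lemma \ref{wall}, $\sup_\psi|\omega-\bo|/\bo\to0$. By Lemmas \ref{overshoot}, \ref{taillemma} and \ref{barw},
\[
\psi^k|\omega-\bo|\lesssim e^{-\mu\xi}+\psi^{-1}\qquad\text{for }\psi\ge1 .
\]
Together these give $\sup_\psi|\omega-\bo|/\Phi\to0$. Fix $\gamma_0$ as in \eqref{sharp}, and then $\xi_1$ such that $|\omega-\bo|\le\gamma_0\Phi$ at $\xi=\xi_1$. By Lemma \ref{comparison}, and since $\mu\ne\lambda$,
\[
|\omega-\bo|\le\alpha_*\varphi+\gamma\Phi\lesssim e^{-\min\{\lambda,\mu\}\xi}\,\bo\,(1+\psi)^{-k}\qquad\text{for }\xi\ge\xi_1 .
\]
Lemma \ref{physical} and the identity $e^\xi=(x+1)^{\frac{m+1}{2}}$ give the estimate for large $x$. On bounded intervals $d$ is bounded. Finally, $b+\lambda<3$.
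\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
The alternative follows from Lemma \ref{continuation} and Theorem \ref{main2}. Assume \eqref{basin}, and take $k=b$, $\xi_1=0$ in \eqref{sharp}. By \eqref{Phi1}, $\omega_0\ge\bo-\gamma_0\Phi$ if $\delta$ is small. Lemmas \ref{comparison} and \ref{barrier} give $\omega\ge\bo/2$ as long as the solution is attached. Hence $u_y(x,0)\ge\frac12\bar u_y(x,0)$, and the first alternative is excluded.
\end{proof}

\begin{proof}[Verification of Example \ref{example}]
Since $\bar u_{yy}(0,0)=p'(0)$ and $\bar u_{yyy}(0,0)=0$, the function $u_0$ satisfies the compatibility condition of Theorem \ref{Oleinik}. For small $\varepsilon$ it is increasing. At equal values of the velocity, its slope is twice that of $\bar u(0,\cdot)$, up to an error $O(\varepsilon)$ confined to $y\le\varepsilon$. Since $Y=\int u\,du/u_y$, it follows that
\begin{equation}\label{strict}
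\omega_0>\bo\ \text{ on }(0,\infty),\qquad\omega_0'(0)>\bo'(0).
\end{equation}
By Theorem \ref{main4} the solution is globally attached, and Theorem \ref{main3} gives the upper bounds. Lemma \ref{comparison} gives $\omega\ge\bo$.

For the lower bounds, use Lemma \ref{barrier} with the lower sign, $\mu=2$, $\xi_1=0$ and
\[
\alpha=\frac{K_2\gamma_0}{2-\lambda}\big(e^{-\lambda\xi}+e^{-2\xi}\big).
\]
Its hypotheses hold because $1<\lambda<2$. At $\xi=0$ we have $V-\bo=\gamma_0\big(\frac{2K_2}{2-\lambda}\varphi-\Phi\big)$. By \eqref{phibound}, this is at most $C\gamma_0\psi$, and it is negative outside a fixed bounded interval. By \eqref{strict}, $V\le\omega$ at $\xi=0$ if $\gamma_0$ is small. Therefore
\[
\omega-\bo\ge\alpha\varphi-\gamma_0e^{-2\xi}\Phi\gtrsim e^{-\lambda\xi}\psi\qquad\text{for }0\le\psi\le1\text{ and large }\xi .
\]
This is the lower bound for the wall shear. For the velocity, take $\psi=1$, and define $z,\bar z$ as in Lemma \ref{physical}. Since $\omega\ge\bo$, we have $z\le\bar z$, and so
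\[
\frac uU-f'(z)\ge\sqrt{\omega(\xi,1)}-\sqrt{\bo(1)}\gtrsim e^{-\lambda\xi}.\qedhere
\]
\end{proof}

\appendix

\section{The First Eigenfunction of $\cL$}\label{app}

Here $\bo$ is the Hartree profile. The variational setting follows \cite[Appendix A]{GZ}. The differences are that the potential is singular and destabilizing, and that the eigenfunction is not explicit.

\begin{proposition}\label{eigenvalue}
There are $\lambda\in(1,2)$ and $\varphi\in C^1([0,\infty))\cap C^\infty((0,\infty))$ such that
\[
\cL\varphi=\lambda\varphi,\qquad\varphi>0\ \text{ on }(0,\infty),\qquad\varphi(0)=0,\qquad\varphi'(0)>0,
\]
and $|\varphi|+|\varphi'|+\sqrt{\bo}\,|\varphi''|\lesssim e^{-\psi^2/5}$.
\end{proposition}

\begin{proof}
Set
\[
\rho=\exp\int_0^\psi\frac{s\,ds}{\sqrt{\bo(s)}},\qquad\sigma=\frac{\rho}{\sqrt{\bo}},\qquad \mathcal V=b+\frac{\bo''}{2\sqrt{\bo}} .
\]
Then $\sigma\cL g=-(\rho g')'-\sigma\mathcal Vg$. By Lemma \ref{barw}, $\rho\sim e^{\psi^2/2}$ and $\sigma(1+|\mathcal V|)\lesssim\rho\,(1+\psi^{-3/2})$.

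\smallskip
\noindent\textbf{Step 1: Existence.} Let $g\in C_c^\infty(0,\infty)$. Since $\rho'\ge\psi\rho$,
\[
\int\psi^2\rho g^2\le\int\psi\rho'g^2\le-2\int\psi\rho gg' .
\]
Combining this with the Cauchy--Schwarz inequality and Hardy's inequality near $0$, we get
\[
\int_0^\infty\rho\,(\psi^{-2}+\psi^2)g^2\,d\psi\lesssim\int_0^\infty\rho g'^2\,d\psi .
\]
Let $\mathcal H$ be the completion of $C_c^\infty(0,\infty)$ in the norm given by the right side. The weight $\sigma(1+|\mathcal V|)$ is $o(\rho(\psi^{-2}+\psi^2))$ at both ends, so $\mathcal H$ embeds compactly into $L^2(\sigma(1+|\mathcal V|)d\psi)$. In particular, $\int\sigma|\mathcal V|g^2\le\frac12\int\rho g'^2+C\int\sigma g^2$. Hence
\[
\lambda:=\inf_{g\in\mathcal H\setminus\{0\}}\frac{\int_0^\infty(\rho g'^2-\sigma\mathcal Vg^2)\,d\psi}{\int_0^\infty\sigma g^2\,d\psi}
\]
is finite and is attained at some $\varphi\ge0$. This function solves
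\begin{equation}\label{ode}
(\rho\varphi')'=-\sigma(\mathcal V+\lambda)\varphi ,
\end{equation}
and it is positive on $(0,\infty)$ by uniqueness for ordinary differential equations.

\smallskip
\noindent\textbf{Step 2: Behavior at the ends.} Near $0$, membership in $\mathcal H$ gives $\varphi=O(\psi^{1/2})$. Then \eqref{ode} gives $\varphi'=O(|\ln\psi|)$, and so $\varphi=O(\psi|\ln\psi|)$. The right side of \eqref{ode} is therefore integrable near $0$, and $\varphi\in C^1([0,1])$. If $\varphi'(0)=0$, then \eqref{ode} gives $\sup_{[0,\psi]}|\varphi'|\lesssim\psi^{1/2}\sup_{[0,\psi]}|\varphi'|$. This forces $\varphi\equiv0$ near $0$, which is false. Hence $\varphi'(0)>0$.

For $\psi\ge1$ we have $\varphi\lesssim(\int_\psi^\infty\rho^{-1})^{1/2}\lesssim\rho^{-1/2}$. Integrating \eqref{ode} over $[1,\psi]$ gives $|\varphi'|\lesssim\psi\rho^{-1/2}$. The bound on $\sqrt{\bo}\,\varphi''$ follows from the equation.

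\smallskip
\noindent\textbf{Step 3: Location of $\lambda$.} Differentiating $\sqrt{\bo}\,\bo''+\psi\bo'=b\bar H$ gives \eqref{key}. Consequently,
\[
\cL(\psi\bo')=-2\sqrt{\bo}\,\bo''=2\psi\bo'-2b\bar H .
\]
For $g=\bo'$ and $g=\psi\bo'$, Green's formula reads
\[
\int_0^\infty\sigma\,(g\cL\varphi-\varphi\cL g)\,d\psi=g(0)\varphi'(0).
\]
Indeed, $\varphi g'=O(\psi^{1/2})$ at $0$, and the boundary term at infinity vanishes by Step 2 and Lemma \ref{barw}. We obtain
\[
(\lambda-1)\int_0^\infty\sigma\bo'\varphi\,d\psi=\bo'(0)\varphi'(0)>0,\qquad
(2-\lambda)\int_0^\infty\sigma\psi\bo'\varphi\,d\psi=2b\int_0^\infty\sigma\bar H\varphi\,d\psi>0 .
\]
Hence $1<\lambda<2$.
\end{proof}

\end{document}
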